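\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newenvironment{pf}
{\begin{trivlist}\item\noindent{\sc Proof. }}{{\hfill$\Box$}\end{trivlist}}
\newenvironment{pfof}[1]
{\begin{trivlist}\item\noindent{\sc Proof of\ #1. }}{{\hfill$\Box$}\end{trivlist}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{Sharp Metastability Threshold for the Kob--Andersen Lattice Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the Kob--Andersen model of a glass, a particle on $\Z^d$ may jump to a
vacant neighbouring site only if it has at least $k$ vacant neighbours both
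before and after the jump. We determine the sharp rate at which the model slows
down as the vacancy density $q$ tends to $0$, for all $2\le k\le d$. For
$d=k=2$, the persistence time and the inverses of the self-diffusion and bulk
diffusion coefficients are all $\exp[(\pi^2/9+o(1))/q]$. This proves a
prediction of Toninelli, Biroli and Fisher. For the original model $d=k=3$ they
are $\exp\exp[(\lambda+o(1))/q]$, where $\lambda\approx0.4039$. In every case
the constant is given by the threshold for $k$-neighbour bootstrap percolation.
The main step is to construct a critical droplet which can travel under the
conservative dynamics, and whose probability is optimal to leading order.

\medskip\noindent
{\bf Key words:} bootstrap percolation, kinetically constrained lattice gas,
metastability, diffusion coefficient
\end{abstract}

\section{Introduction}

Fix integers $2\le k\le d$. A {\em configuration} is an element $\eta$ of
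$\{0,1\}^{\Z^d}$. The site $x$ holds a {\em particle} if $\eta(x)=1$, and is
{\em vacant} if $\eta(x)=0$. For a nearest-neighbour edge $xy$, let
$c_{xy}(\eta)=1$ if each of $x$ and $y$ has at least $k-1$ vacant neighbours
outside $\{x,y\}$, and let $c_{xy}(\eta)=0$ otherwise. The {\em Kob--Andersen
model} \cite{KA} is the Markov process in which the values at $x$ and $y$ are
exchanged at rate $c_{xy}$. We start it from the product measure $\mu$ under
which each site is vacant with probability $q$. This measure is reversible.

Three standard quantities measure the speed of the process. The {\em
persistence time} $\tau$ is the first time at which the origin is vacant. The
{\em self-diffusion coefficient} is
$$D_s=\lim_{t\to\infty}\frac{\E(X_t\cdot e_1)^2}{2t},$$
where $X_t$ is the position of a tagged particle started at the origin. The
{\em bulk diffusion coefficient} $D$ describes the transport of density. It is
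defined by the Green--Kubo variational formula, recalled in (\ref{var}) below.

For $z>0$ let $\beta(z)$ be the positive root of
\begin{equation}\label{beta}
\beta^2=(1-v)\beta+uv,\qquad\text{where } u=1-e^{-z},\quad v=e^{-(k-1)z}.
\end{equation}
Put $g=-\log\beta$, and
$$\lambda=\lambda(d,k)=\int_0^\infty g(z^{d-k+1})\,dz,\qquad
\alpha=\frac1{d-k+1}.$$
Write $\log_{(j)}$ for the $j$-fold iterated logarithm.

\begin{thm}\label{main}
Let $T$ be any one of $\tau$, $1/D_s$ and $1/D$. The following limits hold as
$q\to0$, in probability in the case of $\tau$.
\begin{itemize}
\item[\rm(i)] If $k=2$ then $q^\alpha\log T\to d\,\lambda(d,2)$.
\item[\rm(ii)] If $k\ge3$ then $q^\alpha\log_{(k-1)}T\to\lambda(d,k)$.
\end{itemize}
\end{thm}

The number $\lambda(d,k)$ is the threshold constant for $k$-neighbour bootstrap
percolation. Holroyd \cite{H} proved the existence of the threshold for $d=k=2$
and showed that $\lambda(2,2)=\pi^2/18$. Higher dimensions were treated in
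\cite{BBM,BBDM}, and $\lambda(3,3)\approx0.4039$. Thus on the square lattice
\begin{equation}\label{twod}
D_s=\exp\Big(-\frac{\pi^2/9+o(1)}{q}\Big).
\end{equation}

Kob and Andersen \cite{KA} simulated the case $d=k=3$, and their data suggested
that diffusion stops at a particle density near $0.88$. Toninelli, Biroli and
Fisher \cite{TBF1,TBF2} showed that there is no such transition. They argued
that transport is due to rare mobile cores of vacancies and, using the constant
from \cite{H}, they predicted (\ref{twod}). Blondel and Toninelli \cite{BT}
proved that $D_s>0$ for all $q\in(0,1)$. Quantitative bounds were obtained by
Martinelli, Shapira and Toninelli \cite{MST} for the relaxation time of a box,
by Ertul and Shapira \cite{ES} for $D_s$, and by Shapira \cite{Sh} for $D$. To
our knowledge these are the best previous results. For the diffusion
coefficients they read
$$c_1q^{-\alpha}\le\log T\le c_2q^{-\alpha}\log^2q\qquad(k=2),$$
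$$c_1q^{-\alpha}\le\log_{(k-1)}T\le c_2q^{-\alpha}\qquad(k\ge3),$$
with different constants $c_1,c_2$. For $k=2$ they leave even the order of
$\log T$ undetermined.

The closest sharp result is that of Hartarsky, Martinelli and Toninelli
\cite{HMT}. They proved the analogue of (i) for $\tau$ in the
Fredrickson--Andersen model, where particles are created and destroyed. We take
from their work the idea of a mobile droplet made of nested boxes, each of
which moves inside the next. Their argument resamples the interior of the
droplet by means of Poincar\'e inequalities. Ours transports the droplet rigidly
by explicit permutations, and so respects the conservation law.

The paper is arranged as follows. Section \ref{secbasic} contains notation and
the results which we quote. Section \ref{seclower} proves the lower bounds on
$T$, which are the easier half of the theorem. In Section \ref{seccarriers} we
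deduce the upper bounds from Proposition \ref{carrier}, which asserts the
existence of suitable mobile droplets. The remaining sections prove that
proposition: Section \ref{secplates} supplies probability estimates, Section
\ref{secmachines} treats $k=2$, and Section \ref{seccrosses} treats $k\ge3$.

Here is an outline of the ideas, starting with $d=k=2$. A jump does not change
the bootstrap closure of the set of vacancies. A particle is therefore confined
until a critical droplet appears nearby, and by \cite{H} such droplets have
density about $e^{-2\lambda/q}$. This gives the lower bounds on $T$.

For the upper bounds we must move a droplet. It is easy to move a vacant frame
of side $q^{-1}\log(1/q)$, but such a frame is much too improbable. A typical
critical droplet has only about one vacancy in each of its successive boundary
layers. We cannot afford to line these vacancies up, since that would lose
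entropy of order $q^{-1}\log(1/q)$.

Instead we specify three operations, and call a box which can perform them a
{\em machine}. A machine can rearrange an adjacent layer, trade one site of that
layer with an internal register, and advance by one step. A small vacant cube
is a machine. Our main lemma says that a machine together with an adjacent strip
having no double gap is again a machine: the old machine walks back and forth
through the strip and carries the strip along, one site at a time. Each use of
the lemma multiplies the length and congestion of the paths by a power of $1/q$.
We may enlarge a side by a factor $1+\delta$ each time, so $O(\log(1/q))$ uses
suffice. The resulting droplet has probability
$e^{-(2\lambda+O(\delta))/q}$, and moving it costs only $e^{O(\log^2q)}$.

For $k=3$ there is a different difficulty. The critical droplet has side
$\ell\approx\exp(\lambda q^{-\alpha})$, and to obtain the correct constant we
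may disturb only $\ell^{1+o(1)}$ of its $\ell^d$ sites at any time. We use a
cross made of $d$ thin vacant rods which slide along one another. The tip of a
rod searches the next layer for a rare place at which it can advance. For
$k\ge4$ a vacant cube is enough.

\section{Basic Notation and Results}\label{secbasic}

Throughout, $q$ is small, $o(1)$ refers to $q\to0$, and $C$ denotes constants
depending only on $d$. Distances and diameters are in the $\infty$-norm. A {\em
box} is a product of integer intervals, and a {\em direction} is one of the
vectors $\pm e_i$. The {\em front layer} of a box $B$ in direction $e$ is
$(B+e)\setminus B$. A set is {\em porous} if it contains a vacant site.

A {\em tagged configuration} is a configuration in which one particle is
labelled by the symbol $*$ instead of $1$. Let $\eta^{xy}$ be $\eta$ with the
values at $x$ and $y$ exchanged, and put
$\nabla_{xy}H=H(\eta^{xy})-H(\eta)$. The passage from $\eta$ to $\eta^{xy}$ is
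a {\em legal step} if $c_{xy}(\eta)=1$ and exactly one of $x,y$ is vacant. A
{\em legal path} is a finite sequence of legal steps. The reverse of a legal
path is legal.

Let $(\theta_x\eta)(y)=\eta(x+y)$, with $*$ read as $1$. For a local function
$f$ define
$$H_f(\eta)=\sum_x\big[x_1\eta(x)+f(\theta_x\eta)\big],\qquad
H_f^*(\eta)=x^*_1+f(\theta_{x^*}\eta).$$
The sum is formal, but its increments under finite changes of $\eta$ are well
defined. In the second formula $\eta$ is tagged and $x^*$ is the position of the
tag. Let $\mu^*$ be $\mu$ with the value at the origin replaced by $*$, and put
$$\cD(f)=\sum_{i=1}^d\mu\big[c_{0,e_i}(\nabla_{0,e_i}H_f)^2\big],\qquad
\cD_s(f)=\mu^*\Big[\sum_{\eta'}\big(H_f^*(\eta')-H_f^*(\eta)\big)^2\Big],$$
where $\eta'$ ranges over the results of one legal step from $\eta$. Then
\begin{equation}\label{var}
D=\frac{1}{2q(1-q)}\inf_f\cD(f),\qquad D_s=\frac12\inf_f\cD_s(f),
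\end{equation}
the infima being over local functions. The first formula is the definition of
$D$; see \cite{Sp2,Sh}. The second is Spohn's formula \cite{Sp1}; see
\cite{BT,ES} for the present model.

Let $V$ denote the set of vacant sites. For $U\subset\Z^d$, the bootstrap
closure $\langle U\rangle$ is obtained by repeatedly adding to $U$ any site
with at least $k$ neighbours in the current set. The closure of a subset of a
box stays in that box. Each connected component $J$ of $\langle U\rangle$
satisfies
\begin{equation}\label{comp}
J=\langle U\cap J\rangle .
\end{equation}
We use one substantial result on bootstrap percolation. It is the lower bound
for the sharp threshold, in the form in which it is proved in \cite{H} for
$d=k=2$ and in \cite{BBDM} in general.

\begin{thm}[\cite{H,BBDM}]\label{bp}
For each $\epsilon>0$ there exist $\kappa$ and $n_0$ with the following
property. If $n\ge n_0$ and $q^\alpha\log_{(k-1)}n\le\lambda-\epsilon$, then with
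probability at least $1/2$ every component of $\langle V\cap[1,n]^d\rangle$ has
diameter less than $\kappa\log n$.
\end{thm}

\section{Lower Bound}\label{seclower}

Test functions built from the bootstrap closure were used in \cite{ES,Sh}, and
our argument for $\tau$ follows that of \cite{HMT}.

\begin{pfof}{the lower bounds in Theorem \ref{main}}
Fix $\epsilon\in(0,\lambda)$. Let $m$ be the largest integer for which
$n=\lfloor e^{m/\kappa}\rfloor$ satisfies the hypothesis of Theorem \ref{bp}.
Write $B_s=[-s,s]^d$, and let $\cB_s$ be the event that
$\langle V\cap B_{3s}\rangle$ has a component of diameter at least $s$. Pack a
cube of side $\lfloor e^{s/\kappa}\rfloor$ with disjoint translates of
$B_{3s}$. By independence and Theorem \ref{bp},
\begin{equation}\label{rare}
\mu(\cB_s)\le Cs^de^{-ds/\kappa}\qquad\text{for }s_0\le s\le m,
\end{equation}
where $s_0$ does not depend on $q$.

Let $J_z$ be the component of $z$ in $\langle V\cap(z+B_m)\rangle$, which is
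empty if $z$ is not in this closure. Let $b_z$ be the least first coordinate of
a point of $J_z\cup\{z\}$. Thus $b_z=z_1+f(\theta_z\eta)$ for a local function
$f$ with $|f|\le m$.

Suppose that $\cB_m$ fails. By (\ref{comp}), for $z\in B_{m+1}$ the set $J_z$ is
also the component of $z$ in $\langle V\cap B_{3m}\rangle$. Consider a legal
step across an edge $xy$ which meets $B_m$. The jumping particle has $k$ vacant
neighbours before and after the step. Hence $\langle V\cap B_{3m}\rangle$
contains $x$ and $y$ and is unchanged by the step. It follows that $b_x=b_y$,
and that $J_z$ is unchanged for every $z\in B_{m+1}$.

Consequently, off $\cB_m$, no legal step changes $H_f^*=b_{x^*}$ when the tag is
at the origin. Similarly, if $\tilde f(\eta)=\eta(0)f(\eta)$, then off $\cB_m$
no legal step across an edge at the origin changes
$H_{\tilde f}=\sum_z\eta(z)b_z$. On $\cB_m$ all these increments are at most
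$Cm^{d+1}$, and at most $Cm^d$ edges contribute. So (\ref{var}) and
(\ref{rare}) give
\begin{equation}\label{dupper}
\max\{D,D_s\}\le q^{-1}m^Ce^{-dm/\kappa}.
\end{equation}

Next we claim that $\mu(J_0\ne\emptyset)\to0$. If $J_0$ has diameter $s\le m$
then $\cB_s$ occurs, by (\ref{comp}), and if its diameter is larger then
$\cB_m$ occurs. Thus for each fixed $s_1\ge s_0$,
$$\mu(J_0\ne\emptyset)\le q|B_{s_1}|+\sum_{s\ge s_1}Cs^de^{-ds/\kappa},$$
which proves the claim. At time $\tau$ we have $J_0\ne\emptyset$. But $J_0$ can
change only at a step across an edge meeting $B_m$, made while $\cB_m$ occurs.
By stationarity,
\begin{equation}\label{taulower}
\Pp(\tau\le t)\le o(1)+t\,m^Ce^{-dm/\kappa}.
\end{equation}
Finally, $q^{-1}m^C=e^{o(m)}$ and
$q^\alpha\log_{(k-1)}e^{m/\kappa}\to\lambda-\epsilon$. Since $\epsilon$ is
arbitrary, the lower bounds follow from (\ref{dupper}) and (\ref{taulower}).
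\end{pfof}

\section{Carriers}\label{seccarriers}

We now say precisely what we require of a mobile droplet. Given $\ell$, define
the {\em cells} $Q_z=\ell z+\{0,\dots,\ell-1\}^d$ for $z\in\Z^d$. Let
$\Lambda_z$ be the union of the cells $Q_y$ with $\|y-z\|_\infty\le1$.

A {\em carrier} with parameters $(\ell,M,K,\gamma)$, where $M\ge(3\ell)^d$,
consists of the following objects on one probability space: a configuration
$\eta$ with law $\mu$, a random set $\omega\subset\Z^d$ of {\em good} points,
and configurations $\eta^{z,a}$ for $z\in\Z^d$ and $a\in\{0,1,*\}$. One should
think of $\eta^{z,a}$ as having a droplet in $Q_z$ with passenger $a$. We
require the following.
\begin{itemize}
\item[(C1)] $\Pp(z\notin\omega)\le\gamma$ for all $z$, and the restrictions of
$\omega$ to sets at distance greater than $4$ are independent.
\item[(C2)] The three configurations $\eta^{z,a}$ agree with $\eta$ outside
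$Q_z$. They agree with each other except at one deterministic site of $Q_z$,
the {\em seat}, where $\eta^{z,a}$ has the value $a$.
\item[(C3)] The site $\ell z$ is vacant in $\eta^{z,0}$. The law of
$\eta^{z,0}$ has a density $W_z\le K$ with respect to $\mu$ which depends only
on the sites of $Q_z$.
\item[(C4)] For neighbours $z,z'$ and each $a$, on the event
$\{z,z'\in\omega\}$ there is a random legal path from $\eta^{z,a}$ to a
configuration $\zeta$, such that the pair $(\zeta,\eta^{z',a})$ is exchangeable
given $\omega$. The path has at most $M$ steps, all within $\Lambda_z$. For
every event $\cA$, the expected number of steps which start in $\cA$ (ignoring
the tag) is at most $K\mu(\cA)$.
\end{itemize}

\begin{prop}\label{carrier}
Fix $\epsilon>0$. For all small $q$ there is a carrier such that:
\begin{itemize}
\item[\rm(i)] if $k=2$, then $\log M=O(\log^2q)$,
$\log K\le(d\lambda+\epsilon)q^{-\alpha}$ and $\gamma\le\exp(-q^{-3/2})$;
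\item[\rm(ii)] if $k\ge3$, then $M=K$,
$\log_{(k-1)}K\le(\lambda+\epsilon)q^{-\alpha}$ and $\gamma=o(1)$.
\end{itemize}
\end{prop}

To deduce Theorem \ref{main} we compare the motion of the droplet with a random
walk on $\omega$, as in \cite{TBF2,BT}. We need two lemmas.

\begin{lemma}\label{energy}
For neighbours $z,z'$ let
$$Y=\mathbf 1\{z,z'\in\omega\}\;\E\big[H(\eta^{z',a})-H(\eta^{z,a})\mid\omega\big].$$
If $a\in\{0,1\}$, and $H$ is bounded or equal to $H_f$, then
$$\E Y^2\le MK\sum_{xy\subset\Lambda_z}\mu\big[c_{xy}(\nabla_{xy}H)^2\big].$$
For $H=H_f$ the right side is at most $M^2K\cD(f)$. If $a=*$ and $H=H_f^*$,
then $\E Y^2\le M^2K\cD_s(f)$.
\end{lemma}

\begin{pf}
By exchangeability we may replace $\eta^{z',a}$ by $\zeta$ in the definition of
$Y$. By the Jensen and Cauchy--Schwarz inequalities, $\E Y^2$ is at most $M$
times the expected sum of the squared increments of $H$ along the path in (C4).
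Bound each squared increment by the sum over all legal steps within
$\Lambda_z$ from the same configuration, and apply the last part of (C4). In
the tagged case, sum also over the possible positions of the tag, of which
there are at most $|\Lambda_z|\le M$.
\end{pf}

\begin{lemma}\label{perc}
Let $S=\{0,\dots,n\}^2\times\{0\}^{d-2}$ and $z\in S$. Under {\rm(C1)}, each of
the following events has probability tending to $1$ as $\gamma\to0$, uniformly
in $n\ge1$ and $z$.
\begin{itemize}
\item[\rm(i)] At least $n/2$ vertex-disjoint paths in $S\cap\omega$ join the
left and right sides of $S$.
\item[\rm(ii)] A path in $S\cap\omega$ joins $0$ to $z$.
\end{itemize}
\end{lemma}

\begin{pf}
This is the Peierls argument. Call a self-avoiding path in $S$ with diagonal
steps allowed a {\em chain}. The probability that some chain of $i$ points from
a given start has at least half of its points bad is at most
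$(16\gamma^{1/50})^i$. If (i) fails then, by Menger's theorem and planar
duality, some chain from the top to the bottom of $S$ has fewer than $n/2$ good
points. If (ii) fails then for some $i\ge1$ a chain of $i$ bad points starts
within distance $Ci$ of $0$ or $z$. Now sum over $i$ and the starting point.
\end{pf}

\begin{pfof}{the upper bounds in Theorem \ref{main}}
Take the carrier of Proposition \ref{carrier}. For a local function $f$, let
$G(z)$ be either of
$$\ell^{-1}\E\big[H_f^*(\eta^{z,*})\mid\omega\big],\qquad
\ell^{-1}\E\big[H_f(\eta^{z,1})-H_f(\eta^{z,0})\mid\omega\big].$$
By (C2), $|G(z)-z_1|$ is bounded by a constant $c_f$. Let $\Sigma$ be the sum of
$(G(z)-G(z'))^2$ over the edges $zz'$ of $S\cap\omega$. Along each path in Lemma
\ref{perc} (i), $G$ increases by at least $n-2c_f$, and these paths have total
length at most $(n+1)^2$. By Cauchy--Schwarz, for large $n$ we have
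$\Sigma\ge n^2/5$ with probability at least $1/2$.

On the other hand, $S$ has $2n(n+1)$ edges. By Lemma \ref{energy}, each
contributes to $\E\Sigma$ at most $M^2K\cD_s(f)$ in the first case, and at most
$4M^2K\cD(f)$ in the second. Since $f$ is arbitrary, (\ref{var}) gives
$$\max\{1/D_s,1/D\}\le CM^2K.$$

We turn to $\tau$. It suffices to obtain a bound which is uniform over large
finite boxes, with exchanges allowed only inside the box, because these
processes converge to the one on $\Z^d$. Let $H(\eta)$ be the probability that
$\tau>t$ starting from $\eta$. Then $H$ vanishes when the origin is vacant. The
spectral theorem for the reversible chain killed at time $\tau$ gives
\begin{equation}\label{dir}
\sum_{xy}\mu\big[c_{xy}(\nabla_{xy}H)^2\big]\le2\sup_{r\ge0}re^{-2rt}\le1/t,
\end{equation}
where the sum is over the edges of the box.

Now put $G(z)=\E[H(\eta^{z,0})\mid\omega]$ and $n=\lceil K\rceil$, and define
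$\Sigma$ as before. By (C3) we have $G(0)=0$ and $K\ge1/q$. The densities $W_z$
are independent under $\mu$, with mean $1$ and variance at most $K$. Their
average over $S$ therefore has variance at most $1/K$, so
$$\Pp(\tau>t)=\mu(H)\le K^{-1/2}+\max_{z\in S}\E G(z).$$
By Lemma \ref{energy} and (\ref{dir}), $\E\Sigma\le CMK/t$. If the effective
resistance between $0$ and $z$ in $S\cap\omega$ is at most $R$, then
$G(z)^2\le R\Sigma$.

For $k=2$, all of $S$ is good with probability $1-o(1)$, and then we may take
$R=C\log K$. For $k\ge3$, Lemma \ref{perc} (ii) lets us take $R=(n+1)^2$ with
probability $1-o(1)$. As $0\le G\le1$, in both cases
$$\Pp(\tau>t)\le o(1)+C\sqrt{RMK/t}.$$
The bounds on $M$ and $K$ in Proposition \ref{carrier} now finish the proof.
\end{pfof}

\section{Plates and Ladders}\label{secplates}

The estimates in this section are versions of the growth constructions of
\cite{H,BBM} and the renormalization of \cite{Sch}. We prove them because we
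need a restricted form of growth, which the lattice gas can imitate.

For $0\le j\le k-1$, a {\em $j$-plate} is a box $P$ together with mutually
perpendicular directions $v_1,\dots,v_j$, in each of which $P$ has length $1$.
Its other $d-j$ lengths are its {\em sides}. Declare all vacant sites of $\Z^d$
infected. Then repeatedly infect any $x\in P$ which has at least $k-j$ infected
neighbours other than $x-v_1,\dots,x-v_j$. We call $P$ {\em clearable} if all of
it becomes infected. This event is increasing in $V$, and depends only on the
sites within distance $1$ of $P$.

If $j<k-1$ and $e$ is perpendicular to all the $v_i$, then the front layer of
$P$ in direction $e$, with the directions $v_1,\dots,v_j,e$, is a $(j+1)$-plate.
We call it a {\em face} of $P$. Suppose that a larger $j$-plate contains $P$ and
a clearable face of $P$. In the process for the larger plate, once $P$ is
infected the face becomes infected too.

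Let $d'=d-k+2$, so that $\alpha=1/(d'-1)$. Fix $\delta\in(0,1/2)$ and put
$$m_0=\lceil\log^2q\rceil,\qquad m_{i+1}=m_i+\lceil\delta m_i\rceil.$$
Let $w=m_I$ be the first term which is at least $q^{-3}$. Then $w\le2q^{-3}$ and
$I=O(\log(1/q))$. We build a $(k-2)$-plate with all sides $w$ from its {\em
base}, the sub-plate with sides $m_0$ at its lowest corner. For each $i<I$ in
turn, we lengthen the $d'$ sides, one after another, from $m_i$ to $m_{i+1}$.
We call this sequence of boxes the {\em ladder}.

Each step adds a {\em strip}, which consists of $s=m_{i+1}-m_i$ successive
layers $E_1,\dots,E_s$. Let $E_r^\circ$ be $E_r$ shortened by one site at both
ends of each of its $d'-1$ sides. The strip is {\em traversable} if
$E_1^\circ$ and $E_s^\circ$ are porous and, for every $r<s$, at least one of
\begin{equation}\label{nogap}
E_r^\circ,\quad E_{r+1}^\circ,\quad E_r^\circ+v_1,\quad\dots,\quad
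E_r^\circ+v_{k-2}
\end{equation}
is porous. For $k=2$ the last condition is the absence of double gaps, as in
\cite{H}.

\begin{lemma}\label{ladder}
Given $\epsilon>0$, if $\delta$ and then $q$ are small enough, the probability
that the base is vacant and all strips are traversable is at least
$\exp[-(d'\lambda+\epsilon)q^{-\alpha}]$. On this event the plate is clearable.
\end{lemma}

\begin{pf}
In a $(k-2)$-plate the threshold for infection is $2$. Once the preceding box
is infected, traversability provides an infected site in $E_r$, and the
infection spreads from it over $E_r$. This proves the second assertion.

Suppose each set in (\ref{nogap}) is porous with probability $u=1-e^{-z}$, and
let $a_s$ be the probability that the condition involving (\ref{nogap}) holds
for all $r<s$. Then $a_0=a_1=1$. Conditioning on the first layer gives
$a_s=(1-v)a_{s-1}+uv\,a_{s-2}$, with $v$ as in (\ref{beta}). Hence
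$a_s\ge\beta(z)^s$. Also $a_s^{1/s}\to\beta(z)$, which shows that $g$ is
decreasing. By the Harris inequality, a strip at stage $i$ is traversable with
probability at least
$$q^2\exp\big[-(m_{i+1}-m_i)\,g\big(q(m_i-2)^{d'-1}\big)\big].$$
For small $q$ we have $m_i-2\ge m_{i+1}/(1+2\delta)$. Therefore minus the
logarithm of the required probability is at most
$$(m_0^{d'}+2d'I)\log\frac1q+
d'\int_0^\infty g\Big(q\Big(\frac{t}{1+2\delta}\Big)^{d'-1}\Big)dt.$$
The first term is $o(q^{-\alpha})$, and the second equals
$(1+2\delta)d'\lambda q^{-\alpha}$.
\end{pf}

\begin{lemma}\label{bigplates}
Let $k\ge4$ and $\epsilon>0$. For small $q$ there is an integer $n_1\ge1/q$,
with $\log_{(k-2)}n_1\le(\lambda+\epsilon)q^{-\alpha}$, such that a $1$-plate
with all sides $m\ge n_1$ is clearable with probability at least
$1-e^{-m/n_1}$.
\end{lemma}

\begin{pf}
Let $P_j(m)$ be the least probability that a $j$-plate with sides in
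$\{m,m+1\}$ is clearable. For $j=k-1,\dots,1$ we find $p_j\le q$ and
$n_j\ge1/q$ such that
\begin{equation}\label{ind}
P_j(m)\ge p_j\ \text{ for all }m,\qquad
P_j(m)\ge1-e^{-m/n_j}\ \text{ for }m\ge n_j.
\end{equation}
A porous $(k-1)$-plate is clearable, so we may take $p_{k-1}=q$ and
$n_{k-1}=\lceil1/q\rceil$.

Assume (\ref{ind}) for $j+1$. Build a $j$-plate from one vacant site by adding
faces, keeping its sides within $1$ of each other. By the Harris inequality,
$$P_j(m)\ge q\prod_{i\ge1}P_{j+1}(i)^d\ge p_{j+1}^{Cn_{j+1}}=:p_j.$$
If $j=k-2$, let $b=w$ be given by Lemma \ref{ladder} for $\epsilon/2$, and let
$n_j=\lceil\exp[(\lambda+\epsilon/2)q^{-\alpha}]\rceil$. If $j<k-2$, let
$b=\lceil1/p_j\rceil$ and $n_j=b^2$.

Consider a $j$-plate with sides in $[n_j,2n_j]$. It contains
$\lfloor n_j/(b+2)\rfloor^{d-j}$ sub-plates with sides $b$ which are clearable
independently. In both cases one of these is clearable with probability
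$1-o(1)$. Moreover $n_j^de^{-b/n_{j+1}}\to0$, so with probability $1-o(1)$ all
faces of all sub-plates with sides $b$ are clearable. When both events occur,
the infection passes from each such sub-plate to its unit translates. So the
whole plate is clearable with probability $1-o(1)$.

Now let $m\ge n_j$ and $N=\lfloor m/n_j\rfloor$. Divide a plate with sides in
$\{m,m+1\}$ into a grid of $N^{d-j}$ blocks with sides in $[n_j,2n_j]$. Since
$d-j\ge k-j$, a block which has a fully infected neighbour along each of the
$d-j$ axes becomes fully infected. Hence every connected component of blocks
which never become fully infected must touch two opposite sides of the plate.
Otherwise, choose for each axis a side which the component does not touch; a
block of the component which is extreme in the corresponding diagonal direction
then gives a contradiction.

Thus failure requires a self-avoiding path of $N$ blocks which are not
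clearable. This has probability at most
$N^d(2d)^N(o(1))^{N/2^d}\le e^{-2N}\le e^{-m/n_j}$, and (\ref{ind}) follows.

Finally, $\log(1/p_{k-2})\le q^{-2}$, so $\log n_{k-3}\le Cq^{-2}n_{k-2}$. For
smaller $j$ we have $\log n_j\le n_{j+1}^2$. These inequalities give the bound
on $n_1$.
\end{pf}

\section{Machines}\label{secmachines}

In this section $k=2$. A permutation $\pi$ of finitely many sites acts on
configurations by moving the value at $x$ to $\pi(x)$. We say that $\pi$ is {\em
executable at cost $M$} on a set $\cA$ of configurations if one can choose, for
each $\eta\in\cA$, a legal path from $\eta$ to $\pi\eta$ with at most $M$ steps,
so that no configuration lies on more than $M$ of the paths. Only the action of
$\pi$ on $\cA$ matters. The following rules are immediate, the first because
$\pi$ acts injectively.
\begin{itemize}
\item {\em Composition.} If $\pi$ is executable on $\cA$ at cost $M$, and $\pi'$
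on $\pi\cA$ at cost $M'$, then $\pi'\pi$ is executable on $\cA$ at cost $M+M'$.
\item {\em Cases.} If $\pi$ is executable on $\cA$ and on $\cA'$ at costs $M$
and $M'$, then it is executable on $\cA\cup\cA'$ at cost $M+M'$.
\item {\em Reversal.} If $\pi$ is executable on $\cA$, then $\pi^{-1}$ is
executable on $\pi\cA$ at the same cost.
\end{itemize}

Consider a box $B$, a set $Z\subset B$ of {\em registers}, a further site of $B$
called the {\em seat}, and an event $\cR$ which depends only on the remaining
sites of $B$. The seat may hold any of $0,1,*$, and every other site holds $0$
or $1$. For a direction $e$, let $L$ be the front layer of $B$. The {\em shift}
$S_e$ is the permutation of $B\cup L$ which translates $B$ by $e$ and translates
$L$ onto the rear layer $B\setminus(B+e)$.

We call $(B,Z,\cR)$ a {\em machine of cost $M$} if, for every direction $e$,
each of the following is executable at cost $M$ by steps inside $B\cup L$.
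\begin{itemize}
\item[(M1)] The transposition $(x\,y)$, for $x,y\in L$, on the event $\cR$.
\item[(M2)] The transposition $(x\,z)$, for $x\in L$ and $z\in Z$, on the event
that $\cR$ holds and $(L\setminus\{x\})\cup(L+e)$ is porous.
\item[(M3)] The shift $S_e$, on the event that $\cR$ holds and $L$ is porous.
\end{itemize}
A translate of a machine is a machine. Note that these operations must work
whatever the registers contain. Below, all boxes have sides between $10$ and
$\ell$.

\begin{lemma}\label{swap}
Suppose that {\rm(M1)} and {\rm(M2)} hold at cost $M$, and that $Z\ne\emptyset$.
Let $F$ and $F'$ be the front layers of $B$ in directions $-e$ and $e$. The
permutation which interchanges corresponding sites of $F$ and $F'$ is executable
at cost $\ell^CM$ on the event that $\cR$ holds and either
\begin{itemize}
\item[\rm(i)] $F-e$ and $F'+e$ are both porous, or
\item[\rm(ii)] $F$ and $F'$ are both porous.
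\end{itemize}
\end{lemma}

\begin{pf}
For corresponding sites $x\in F$ and $x'\in F'$, and $z\in Z$, we have
$(x\,x')=(x\,z)(x'\,z)(x\,z)$. In case (i), (M2) permits all of these
transpositions.

In case (ii), split into cases according to the positions of one vacancy in $F$
and one in $F'$. By (M1), transpose them to a fixed pair of corresponding sites.
Then (M2) allows us to interchange every other pair. The fixed pair needs no
interchange, since both of its sites are vacant. Finally undo the two
preliminary transpositions, each of which now acts on the opposite layer.
\end{pf}

\begin{lemma}\label{base}
Suppose that $Z\neq\emptyset$, and that the registers and the seat are at
distance at least $5$ from each other and from the complement of $B$. Let $\cR$
be the event that all other sites of $B$ are vacant. Then $(B,Z,\cR)$ is a
machine of cost $\ell^C$.
\end{lemma}

\begin{pf}
Every site of $L$ has a vacant neighbour in $B$, so $c_{xy}=1$ for all edges
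$xy$ of $L$. Any transposition in $L$ is a product of at most $2d\ell$
transpositions across such edges. This gives (M1).

For (M2), split according to the position of a vacancy
$y\in(L\setminus\{x\})\cup(L+e)$. Conjugating by a transposition from (M1), we
may assume that $x$ is a neighbour of $y$. Choose a self-avoiding lattice path
from $x$ to $z$ which after its first step stays in $B$, avoiding the seat and
the other registers. Move the value at $x$ to $z$ by successive exchanges along
this path, and then move the old value of $z$ back to $x$ in the same way. At
each exchange, the only particles in $B$ off the edge in use are at registers or
the seat. So each endpoint in $B$ has a vacant neighbour off the edge, and $x$
has the vacant neighbour $y$.

For (M3), let $F$ be the rear layer of $B$, which is vacant. The preceding
arguments also apply to $B\setminus F$. So Lemma \ref{swap} (ii) interchanges
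$F$ and $L$. It remains to move the value of each register and of the seat by
$e$, and these steps are legal.
\end{pf}

The next lemma is the main step of the paper.

\begin{lemma}\label{extend}
Let $(B,Z,\cR)$ be a machine of cost $M$, and let $z_0\in Z$. Let $b$ be the
length of $B$ in direction $e_1$, and let $1\le s<b$. Let $B'$ consist of $B$
and the strip formed by the next $s$ layers $E_1,\dots,E_s$ in direction $e_1$.
Let $\cR'$ be the event that $\cR$ holds, $z_0$ is vacant, and the strip is
traversable. Then $(B',Z\setminus\{z_0\},\cR')$ is a machine of cost $\ell^CM$.
The same holds with any $e_i$ in place of $e_1$.
\end{lemma}

\begin{pf}
We refer to the given machine as the {\em core}. Each operation below is
obtained from operations of the core by a bounded number of nested uses of the
three rules, each use involving at most $\ell^C$ terms. The bound on the cost
follows from this, so we need only describe the operations and check their
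hypotheses.

\medskip\noindent{\em Step 1: walking.}
Call a sequence of layers {\em passable} if its first and last members are
porous, and of any two consecutive members at least one is porous. Suppose that
the core, with $z_0$ vacant, sits in a passable sequence $F_1,\dots,F_n$ of
layers with the same cross-section as itself:
$$F_1\ \cdots\ F_j\ \ [\text{core}]\ \ F_{j+1}\ \cdots\ F_n .$$
We say that it is in {\em position} $j$. We claim that for $0\le j<n$ the shift
to position $j+1$ is executable at cost $4M$.

If $F_{j+1}$ is porous, this is (M3). Otherwise $F_j$ and $F_{j+2}$ exist and
are porous. Using $F_{j+2}$ in (M2), exchange a fixed site of $F_{j+1}$ with
$z_0$. Now $F_{j+1}$ is porous, and (M3) applies. Then, using $F_j$ in (M2) in
direction $-e_1$, return the borrowed vacancy to $z_0$. This proves the claim.

By reversal, the core can {\em walk} between any two positions. Walking
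preserves the order and contents of the layers, and the contents of the core.
On $\cR'$ the sequence $E_1,\dots,E_s$ is passable.

\medskip\noindent{\em Step 2: properties {\rm(M1)} and {\rm(M2)}.}
Let $L$ be the front layer of $B'$ in direction $e$. For $e=-e_1$ these
properties are inherited from the core. For $e=e_1$, walk to position $s$,
perform the operation, and walk back.

Suppose that $e\perp e_1$. In position $j$, the front layer of the core is a
subset $L_j$ of $L$. Every edge of $L$ lies in some $L_j$. The transposition
across it can be executed by walking to position $j$, using (M1), and walking
back. Products of these give (M1) for $B'$.

For (M2), split according to the position of a vacancy
$y\in(L\setminus\{x\})\cup(L+e)$, and choose $j$ with
$y\in L_j\cup(L_j+e)$. Conjugating by a transposition in $L$ which fixes $y$,
we may assume that $x\in L_j\setminus\{y\}$. Walk to position $j$, use (M2) for
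the core, and walk back.

\medskip\noindent{\em Step 3: shifts along $e_1$.}
Let the front layer $L$ in direction $e_1$ be porous. In this step we name
layers by their original contents. Each of the sequences
$$E_1,\dots,E_j,L,E_{j+1},\dots,E_s\qquad(0\le j\le s)$$
is passable, and initially we have the one with $j=s$. Given the sequence with
index $j\ge1$, walk to the position between $E_j$ and $L$, and interchange these
two layers. If $E_j$ is porous, Lemma \ref{swap} (ii) allows this. If it is not,
then $1<j<s$ and $E_{j-1},E_{j+1}$ are porous, so Lemma \ref{swap} (i) applies.
After doing this for $j=s,\dots,1$ we have the arrangement
$$L\ \ [\text{core}]\ \ E_1\ \cdots\ E_s,$$
which is the result of shifting $B'$. The shift in direction $-e_1$ follows by
reversal.

\medskip\noindent{\em Step 4: shifts in a direction $e\perp e_1$.}
Let $L$ and $L_j$ be as in Step 2, with $L$ porous. Since $s<b$, there is a site
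$y$ which lies in all of $L_0,\dots,L_s$. We may assume that $y$ is vacant.
Indeed, by (M1) for $B'$ we can transpose a vacancy of $L$ to $y$ before the
shift, and undo this transposition on the opposite side afterwards.

The shift of $B'$ is the product of the shift of $B$ and the cyclic shifts in
direction $e$ of the sets $\hat E_j=E_j\cup(E_j+e)$. None of the sets
$\hat E_j$ contains $y$.

For $j=1,\dots,s$ in turn, walk to position $j-1$. The layer $E_j$ is then in
its original place, next to the core, so (M1) gives every transposition in
$E_j$. We also obtain every transposition in $E_j+e$: shift the core in
direction $e$, which is possible because $y$ is vacant, use (M1), and shift
back. Every edge of $\hat E_j$ lies in $E_j$ or in $E_j+e$. We can therefore
execute the cyclic shift of $\hat E_j$, with no walking in the meantime.

This cyclic shift moves $E_j^\circ$ to $E_j^\circ+e$, which is a subset of
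$E_j$. So the sequence of layers is still passable, and we may go on to the next
$j$. At the end, walk back to position $0$ and shift the core in direction $e$.
\end{pf}

\begin{pfof}{Proposition \ref{carrier} {\rm(i)}}
Apply Lemma \ref{ladder} with $\epsilon/2$, and let $\ell=w$. Here $d'=d$, and
the plate is the cell $Q_0$. Its base has room for a seat and $dI$ registers as
in Lemma \ref{base}. Apply Lemma \ref{extend} to the $dI$ strips of the ladder,
using up one register each time. We obtain a machine on $Q_0$ of cost
$$M_0\le\ell^{C(I+1)}=\exp O(\log^2q).$$
Its event $\cR$ says that the base, apart from the seat, is vacant and that all
strips are traversable. Hence
$\rho:=\mu(\cR)\ge\exp[-(d\lambda+\epsilon/2)q^{-\alpha}]$.

Call $z$ good if, in $\eta$, each of the $d\ell$ layers of $Q_z$ perpendicular
to an axis is porous. Then (C1) holds with
$\gamma=d\ell e^{-q\ell}\le\exp(-q^{-3/2})$. Let $\xi$ be a configuration on
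$Q_0$ with law $\mu(\,\cdot\mid\cR)$, independent of $\eta$. Let $\eta^{z,a}$ be
$\eta$ with $Q_z$ overwritten by a translate of $\xi$, and with $a$ in the seat.
Then (C2) holds, and (C3) holds with $W_z\le1/(q\rho)$.

If $z$ and $z'=z+e$ are good, then $\ell$ successive shifts execute the
permutation $\sigma$ which interchanges the cells $Q_z$ and $Q_{z'}$, at cost
$\ell M_0$. The endpoint is $\zeta=(\sigma\eta)^{z',a}$. Given $\omega$, the
pair $(\sigma\eta,\eta)$ is exchangeable, and hence so is
$(\zeta,\eta^{z',a})$.

Put $M=(3\ell)^dM_0$. Ignoring the tag, the starting configuration has density
at most $1/(q\rho)$. Legal steps preserve the $\mu$-weight of the configuration
in $\Lambda_z$. A configuration can be tagged in at most $M$ ways, each of which
lies on at most $M$ paths, and each path has at most $M$ steps. So (C4) holds
with $K=M^3/(q\rho)$, which satisfies the required bound.
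\end{pfof}

\section{Crosses}\label{seccrosses}

In this section $k\ge3$. We use two lengths $w\le\ell$, with $\ell$ a multiple
of $4$. If $k=3$, let $w$ be given by Lemma \ref{ladder} for $\epsilon/2$, and
let
$$\ell=4\big\lceil\exp[(\lambda+\epsilon/2)q^{-\alpha}]\big\rceil.$$
If $k\ge4$, let $w=\ell=4n_1^2$, where $n_1$ is given by Lemma \ref{bigplates}
for $\epsilon/2$. Call $z$ {\em good} if $\eta$ has the following properties.
\begin{itemize}
\item[(G1)] Every cube of side $w$ in $\Lambda_z$ has at most $q^{1/2}w^d$
vacant sites.
\item[(G2)] Every $1$-plate with sides $\ell$ in $\Lambda_z$ contains a
clearable sub-plate with sides $w$.
\item[(G3)] Every axis-parallel segment of $w$ sites in $\Lambda_z$ is porous.
\end{itemize}
Then (C1) holds with $\gamma=o(1)$. For (G1) and (G3) this follows from the
Chernoff bound and a union bound. For (G2) with $k\ge4$ it follows from Lemma
\ref{bigplates}. For $k=3$ we have $d'=d-1\ge2$, and each plate in (G2) contains
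$\lfloor\ell/(w+2)\rfloor^{d-1}$ sub-plates which are clearable independently.
By Lemma \ref{ladder}, all of them fail with probability at most
$\exp(-q^{-2})=o(\ell^{-d})$.

For boxes $U\subset B$, the {\em cross} $A(B,U)$ is the union of $d$ {\em rods}.
The $i$th rod is obtained by extending $U$ along the $i$th axis to the full
length of $B$. We allow only the following crosses. The box $B$ is a cube of
side $\ell$, or the union of such a cube and its translate by a direction. The
box $U$ has the same form, with $w$ in place of $\ell$. For $k\ge4$ a cross is
simply the box $B$. The {\em storage sites} of a cross $A$ form the set
$$Z(A)=\{x\in4\Z^d:\ x+\{-2,\dots,2\}^d\subset A\}.$$

Let $A_z$ be the cross with $B=Q_z$ and $U=\ell z+\{0,\dots,w-1\}^d$, and let
$N=|A_z|\le d\ell w^{d-1}$. Every cross satisfies
$$|A|=(1+o(1))N,\qquad|Z(A)|=(1+o(1))4^{-d}N.$$
With $V$ the vacant set of $\eta$, define
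$$\nu(A)=|A|-|A\cap V|-N+\lfloor4^{-d}N/2\rfloor .$$
If $z$ is good and $A\subset\Lambda_z$, then $|A\cap V|=o(N)$ by (G1), so
\begin{equation}\label{half}
\nu(A)=(1/2+o(1))\,|Z(A)|.
\end{equation}
Let $\cC_0(A)$ be the set of configurations which agree with $\eta$ outside
$A$, and have exactly $\nu(A)$ particles in $A$, all on storage sites. Define
$\cC_1(A)$ and $\cC_*(A)$ in the same way, with one extra particle, which in the
second case is tagged. The choice of $\nu(A)$ ensures that a member of
$\cC_a(A)$ has fewer particles than $\eta$ by an amount which does not depend
on $A$.

\begin{lemma}\label{cross}
Let $z$ be good, let $z'$ be a neighbour of $z$, and let $a\in\{0,1,*\}$. Any
member of $\cC_a(A_z)$ is joined to any member of $\cC_a(A_{z'})$ by a legal
path, each configuration of which agrees with $\eta$ outside some cross
contained in $\Lambda_z$.
\end{lemma}

\begin{pf}
First consider one cross $A$. Every site of $A$ has at least $d$ neighbours in
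$A\setminus Z(A)$, and the set $A\setminus Z(A)$ is connected. Since $k\le d$,
one particle can move freely through $A\setminus Z(A)$, and into or out of
storage, while the other particles in $A$ are stored. By (\ref{half}) there are
free storage sites. Hence all members of $\cC_a(A)$ are joined to each other
by steps within $A$.

Next let $A\subset A'$ be crosses. Suppose the particles of $A'\setminus A$ can
be removed one at a time, in such a way that each, when its turn comes, has a
neighbour in $A$ and $k-1$ other vacant neighbours. The neighbour in $A$ is not
a storage site, so the particle can jump to it and then go into storage. There
is enough room, by (\ref{half}) and because $|A'\setminus A|=o(N)$. The result
lies in $\cC_a(A')$. In this situation we say that $A$ and $A'$ are {\em
linked}. We use two kinds of link. In both, $U$ is a cube of side $w$.

\medskip\noindent{\em Sliding, for $k=3$.}
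Suppose $U$ and $U+e$ lie in $B$, and put $U'=U\cup(U+e)$. To pass from
$A(B,U)$ to $A(B,U')$ we must empty the front layer, in direction $e$, of each
rod perpendicular to $e$. Cut such a layer into slices perpendicular to the axis
of its rod. The slices next to $U$ lie in the rod parallel to $e$, and we empty
the others in order, working outwards from these.

Every site of the current slice has a vacant neighbour in its rod, and another
in the preceding slice. The slice is connected, and it is porous by (G3), since
$d\ge3$. So its particles can be removed in an order in which each also has a
vacant neighbour in the slice. Thus $A(B,U)$ is linked to $A(B,U')$, and by
symmetry so is $A(B,U+e)$. In this way $U$ can be moved anywhere in $B$.

\medskip\noindent{\em Advancing.}
Let $B$ be a cube of side $\ell$, and put $B'=B\cup(B+e)$. By (G2) we can choose
$U\subset B$ so that the $1$-plate $A(B',U)\setminus A(B,U)$, with direction
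$e$, is clearable. Remove its particles in the order in which they are
infected. The particle at $x$ then has the neighbour $x-e$ in the cross, and
$k-1$ other vacant neighbours. Thus $A(B,U)$ is linked to $A(B',U)$. In the same
way, $A(B+e,\tilde U)$ is linked to $A(B',\tilde U)$ for a suitable cube
$\tilde U\subset B+e$.

\medskip
If $k\ge4$ then $A(B',U)=A(B',\tilde U)=B'$. If $k=3$ we can pass between any
two choices of the small cube by sliding. In either case, the crosses in $B$ are
joined by links to those in $B+e$. Repeating this $\ell$ times with $e=z'-z$
leads from $A_z$ to $A_{z'}$.
\end{pf}

\begin{pfof}{Proposition \ref{carrier} {\rm(ii)}}
Take $\ell z+(4,\dots,4)\in Z(A_z)$ as the seat. To define $\eta^{z,a}$, start
from $\eta$, make $A_z$ vacant, put $a$ in the seat, and put particles on the
first $\max\{\nu(A_z),0\}$ of the other storage sites in lexicographic order.
Then (C2) holds, and (C3) holds with $W_z\le q^{-N}$.

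For good neighbours $z,z'$, Lemma \ref{cross} gives a legal path from
$\eta^{z,a}$ to $\zeta=\eta^{z',a}$. We may assume that it repeats no
configuration. There are at most $\ell^C$ crosses in $\Lambda_z$, each with at
most $2N$ sites. So the path has at most $\ell^C3^{2N}$ steps. For a given cross
$A$ and event $\cA$, the probability that $\eta$ agrees outside $A$ with some
member of $\cA$ is at most $q^{-2N}\mu(\cA)$. Therefore (C4) holds with
$$M=K=q^{-CN}.$$
If $k=3$, then $N\le d\ell(2q^{-3})^{d-1}$, so
$\log\log K\le\log\ell+O(\log(1/q))$. If $k\ge4$, then $\log K\le n_1^C$, so
$\log_{(k-1)}K\le\log_{(k-2)}n_1+O(1)$. In both cases
$\log_{(k-1)}K\le(\lambda+\epsilon)q^{-\alpha}$ for small $q$.
\end{pfof}

This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{BBDM} J. Balogh, B. Bollob\'as, H. Duminil-Copin and R. Morris.
The sharp threshold for bootstrap percolation in all dimensions.
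{\em Trans. Amer. Math. Soc.} 364 (2012), 2667--2701.

\bibitem{BBM} J. Balogh, B. Bollob\'as and R. Morris.
Bootstrap percolation in three dimensions.
{\em Ann. Probab.} 37 (2009), 1329--1380.

\bibitem{BT} O. Blondel and C. Toninelli.
Kinetically constrained lattice gases: tagged particle diffusion.
{\em Ann. Inst. H. Poincar\'e Probab. Statist.} 54 (2018), 2335--2348.

\bibitem{ES} A. Ertul and A. Shapira.
Self-diffusion coefficient in the Kob--Andersen model.
{\em Electron. Commun. Probab.} 26 (2021).

\bibitem{HMT} I. Hartarsky, F. Martinelli and C. Toninelli.
Sharp threshold for the FA-2f kinetically constrained model.
{\em Probab. Theory Related Fields} 185 (2023), 993--1037.

\bibitem{H} A. E. Holroyd.
Sharp metastability threshold for two-dimensional bootstrap percolation.
{\em Probab. Theory Related Fields} 125 (2003), 195--224.

\bibitem{KA} W. Kob and H. C. Andersen.
Kinetic lattice-gas model of cage effects in high-density liquids and a test of
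mode-coupling theory of the ideal-glass transition.
{\em Phys. Rev. E} 48 (1993), 4364--4377.

\bibitem{MST} F. Martinelli, A. Shapira and C. Toninelli.
Diffusive scaling of the Kob--Andersen model in $\Z^d$.
{\em Ann. Inst. H. Poincar\'e Probab. Statist.} 56 (2020), 2189--2210.

\bibitem{Sch} R. H. Schonmann.
On the behavior of some cellular automata related to bootstrap percolation.
{\em Ann. Probab.} 20 (1992), 174--193.

\bibitem{Sh} A. Shapira.
Hydrodynamic limit for the Kob--Andersen model.
{\em Ann. Appl. Probab.} 33 (2023).

\bibitem{Sp1} H. Spohn.
Tracer diffusion in lattice gases.
{\em J. Statist. Phys.} 59 (1990), 1227--1239.

\bibitem{Sp2} H. Spohn.
{\em Large Scale Dynamics of Interacting Particles.} Springer, 1991.

\bibitem{TBF1} C. Toninelli, G. Biroli and D. S. Fisher.
Spatial structures and dynamics of kinetically constrained models of glasses.
{\em Phys. Rev. Lett.} 92 (2004), 185504.

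\bibitem{TBF2} C. Toninelli, G. Biroli and D. S. Fisher.
Cooperative behavior of kinetically constrained lattice gas models of glassy
dynamics. {\em J. Statist. Phys.} 120 (2005), 167--238.

\end{thebibliography}

\end{document}
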